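\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}

\begin{document}

\title{A planar spectral set with no periodic spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A spectrum of a set $\Omega\subset\R^d$ is a set of frequencies whose exponentials form an orthogonal basis of $L^2(\Omega)$. Every spectrum of a bounded subset of the line is periodic. We construct a finite union of rectangles in the plane which has a spectrum, but no periodic spectrum, and in fact no spectrum of finite local complexity. Thus the spectral analogue of the periodic tiling conjecture fails in every dimension $d\ge2$. Irrational vertices are unavoidable: we prove that every planar spectral polygonal set with rational vertices has a periodic spectrum, and that spectrality of rational polygonal sets is decidable.
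\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be a bounded measurable set of positive measure. It is called a \emph{spectral set} if $\{e^{2\pi i\lambda\cdot x}\}_{\lambda\in\Lambda}$ is an orthogonal basis of $L^2(\Omega)$ for some $\Lambda\subset\R^d$, and $\Lambda$ is then a \emph{spectrum} of $\Omega$. We call $\Lambda$ \emph{periodic} if it is a finite union of translates of one lattice of full rank.

\medskip

Fuglede \cite{F} proved that $\Omega$ has a lattice spectrum exactly when it tiles by the dual lattice, and conjectured that the spectral sets are the translational tiles. The conjecture is false for $d\ge3$ \cite{T,KM,KM2} and, by recent work of Zhang \cite{Z}, for $d=2$. These counterexamples leave open a basic question about the spectra themselves:

\medskip

{\em Does every spectral set have a periodic spectrum?}

\medskip

\noindent
Sets with a periodic spectrum are described by finite complex Hadamard matrices (Pedersen \cite{P}; see also Lagarias and Wang \cite{LW}). So the question is whether spectrality always has a finite origin.

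\medskip

In dimension one the answer is yes. Bose and Madan \cite{BM} proved that every spectrum of a finite union of intervals is periodic, and Iosevich and Kolountzakis \cite{IK} extended this to all bounded sets. Fu and Song \cite{FS} recently proved that these spectra are rational after normalization. On the $p$-adic line, spectral sets are described by finite $p$-homogeneous trees \cite{FFS,FFLS}. Shi \cite{Shi} studied spectral measures on $\Q_p$ and their spectra by means of such trees, and discussed how the one-dimensional picture breaks down in higher dimensions. That discussion was the starting point of the present paper.

In $\R^d$ the answer is yes for convex bodies, by the theorem of Lev and Matolcsi \cite{LM}. It is also yes for finite unions of lattice cubes \cite{KM}, a class which contains all the counterexamples cited above. We know of no published example, in any dimension, for which the answer is no.

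The corresponding question for tilings is the periodic tiling conjecture. It holds in $\Z^2$ \cite{B,GT1} and for rational polygonal sets in $\R^2$ \cite{DGGM}. Greenfeld and Tao \cite{GT2} disproved it in high dimensions, and a recent preprint \cite{O} does so in dimension three.

\medskip

We show that the spectral question has a negative answer already in the plane. Recall that $\Lambda$ has \emph{finite local complexity} if $\Lambda-\Lambda$ meets every ball in a finite set. Periodic sets, arbitrary subsets of lattices and cut-and-project sets all have this property.

\begin{thm}\label{thm:main}
There is a finite union $E\subset\R^2$ of axis-parallel rectangles such that, for every $d\ge2$, the set $E\times[0,1]^{d-2}$ has the following properties.
\begin{itemize}
\item[(1)] It has a spectrum which is the union of two periodic sets.
\item[(2)] None of its spectra has finite local complexity. In particular, it has no periodic spectrum.
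\end{itemize}
\end{thm}

By \cite{IK}, the range $d\ge2$ is the best possible. The vertices of $E$ involve irrational numbers, and our second theorem shows that this is necessary. A \emph{rational polygonal set} is a finite union of triangles with vertices in $\Q^2$.

\begin{thm}\label{thm:rational}
Every spectral rational polygonal set has a spectrum which is invariant under $q\Z^2$ for some positive integer $q$.
\end{thm}

\begin{cor}\label{cor:decidable}
There is an algorithm which decides whether a given rational polygonal set is spectral.
\end{cor}

These two statements are the spectral counterparts of the results of \cite{B,DGGM}. Their proofs do not use tilings.

\subsection*{Rough idea of the proof}
We take two sets $A,A'\subset\R$ of $210$ points. Each is a sum of $p$-homogeneous sets for $p=2,3,5,7$, but for each $p$ the two trees branch at different levels. They have no common spectrum. They do have a common \emph{fractional} spectrum, that is, an average of spectra of $A$ which is also an average of spectra of $A'$. Each of the four primes has to occur in the denominators of such an average. The main point is to find one which splits into two mutually orthogonal parts, one with denominator $315$ and the other with denominator $2$.

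The second dimension is used to clear the denominators. We add to $A$ and $A'$ two long arithmetic progressions, one for each part. Their lengths are coprime, and this allows us to choose their slopes independently. We obtain two planar sets with a common spectrum made of two incommensurable periodic pieces, and we interlace them to form $E$. A spectrum of finite local complexity can be aligned with at most one of the two progressions. It then lacks either the prime $2$ or the prime $3$, and a counting argument gives a contradiction.

Reducing a problem about one set to a problem about common spectra of several sets is a known device; see \cite{KM,DJ}. Fractional spectra are related to the weak tilings of \cite{LM,KMMS}.

\subsection*{Structure of the paper}
Section \ref{sec:pre} collects standard facts. Section \ref{sec:finite} contains the finite construction. In Section \ref{sec:zeros} we study exponential polynomials which vanish on large difference sets. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Theorem \ref{thm:rational} and Corollary \ref{cor:decidable} are proved in Section \ref{sec:rational}. Section \ref{sec:questions} states two questions.

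\section{Orthogonal sets and spectra}\label{sec:pre}

We use the following notation.

\medskip
\begin{center}
\begin{tabular}{|c|l|}
\hline $e(t)$ & $e^{2\pi it}$\\
\hline $F_\Omega(\xi)$ & $\int_\Omega e(-\xi\cdot x)\,dx$\\
\hline $D_n(t)$ & $\sum_{j=0}^{n-1}e(-jt)$, which vanishes exactly on $\frac1n\Z\setminus\Z$\\
\hline $|\Omega|$, $\sharp S$ & Lebesgue measure, cardinality\\
\hline
\end{tabular}
\end{center}
\medskip

A set $\Lambda$ is \emph{orthogonal} for $\Omega$ if $F_\Omega(\lambda-\lambda')=0$ for all distinct $\lambda,\lambda'\in\Lambda$. Put $f_\Omega=|F_\Omega|^2/|\Omega|^2$, so that $\int f_\Omega=1/|\Omega|$. Weak convergence of uniformly separated sets means vague convergence of their counting measures $\delta_\Lambda$.

\begin{prop}[see \cite{K1,GL}]\label{prop:standard}
Let $\Omega\subset\R^d$ be bounded and of positive measure.
\begin{itemize}
\item[(1)] There is $\delta>0$ such that every orthogonal set is $\delta$-separated.
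\item[(2)] An orthogonal set $\Lambda$ satisfies $f_\Omega*\delta_\Lambda\le1$. It is a spectrum if and only if equality holds almost everywhere.
\item[(3)] If $\Lambda$ is a spectrum, then $\rho^{-d}\,\sharp(\Lambda\cap(x+[0,\rho)^d))\to|\Omega|$ as $\rho\to\infty$, uniformly in $x$.
\item[(4)] A weak limit of spectra is a spectrum.
\end{itemize}
\end{prop}

\begin{lem}\label{lem:complete}
If an orthogonal set $\Lambda$ is a finite disjoint union of translated lattices and has density at least $|\Omega|$, then it is a spectrum.
\end{lem}
\begin{proof}
The Fourier transform of $f_\Omega$ has compact support. By Poisson summation, $f_\Omega*\delta_\Lambda$ agrees almost everywhere with a finite linear combination of exponentials. This almost periodic function is at most $1$ and has mean value at least $1$, so it equals $1$.
\end{proof}

\section{Two sums of $p$-homogeneous sets}\label{sec:finite}

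Put
$$
(a_2,a_3,a_5,a_7)=\left(\tfrac12,\tfrac13,\tfrac15,\tfrac1{49}\right),\qquad
(a_2',a_3',a_5',a_7')=\left(\tfrac14,\tfrac19,\tfrac1{25},\tfrac17\right).
$$
With $p$ running over $2,3,5,7$, let
$$
A=\Big\{\sum_p j_pa_p:0\le j_p<p\Big\},\qquad
\Psi(\eta)=\sum_{a\in A}e(-a\eta)=\prod_pD_p(a_p\eta),
$$
and define $A'$ and $\Psi'$ in the same way from the $a_p'$. Each of $A,A'$ consists of $210$ distinct multiples of $210^{-2}$.

For an integer $n$ write $n\equiv l_p+ph_p\pmod{p^2}$ with $0\le l_p,h_p<p$. These eight digits may be prescribed arbitrarily, and they determine $n$ modulo $210^2$. For integers $n$ and $\tilde n$ we have the following rules.
\begin{itemize}
\item[(Z)] $\Psi(n-\tilde n)=0$ if and only if the triples $(l_2,l_3,l_5)$ of $n$ and $\tilde n$ differ, or their digits $l_7$ agree and their digits $h_7$ differ.
\item[(Z$'$)] $\Psi'(n-\tilde n)=0$ if and only if their digits $l_7$ differ, or for some $p\in\{2,3,5\}$ their digits $l_p$ agree and their digits $h_p$ differ.
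\end{itemize}

\subsection{A common fractional spectrum in two parts}
Set
$$K_1=315,\qquad K_2=2,\qquad r_1=208,\qquad r_2=2.$$

\begin{prop}\label{prop:design}
There are disjoint finite sets $I_1,I_2$ with $\sharp I_c=r_cK_c$, integers $n_i$ for $i\in I_1\cup I_2$, and maps $k,k':I_c\to\{0,\dots,K_c-1\}$ for $c=1,2$, such that the following holds for all $i\ne j$.
\begin{itemize}
\item[(1)] If $i\in I_1$ and $j\in I_2$, then $\Psi(n_i-n_j)=\Psi'(n_i-n_j)=0$.
\item[(2)] If $i,j\in I_c$ and $k(i)=k(j)$, then $\Psi(n_i-n_j)=0$.
\item[(3)] If $i,j\in I_c$ and $k'(i)=k'(j)$, then $\Psi'(n_i-n_j)=0$.
\end{itemize}
\end{prop}

\begin{proof}
We specify each $n_i$ by its digits. The set $I_2$ has one element for each of the four values of $(l_2,h_2)$, and all other digits are $0$. On $I_2$ put $k=h_2$ and $k'=l_2$. Then (2) and (3) hold for $c=2$.

Let $I_1$ be the set of all tuples $(k',l_7,h_2,h_3,h_5)$ with $0\le k'<315$ and $(l_7,h_3,h_5)\ne(0,0,0)$. It has $315\cdot208$ elements. We first define the digits $l_2$ and $w=(l_3,l_5)$ of these elements, and then $h_7$ and $k$.

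\smallskip
\emph{Elements with $l_7\ne0$.} Let $l_2$ be the parity of $l_7$. For each fixed $l_7\neq 0$, let $w$ be a function of $(k',h_2)$ which takes each of the values $(1,0)$ and $(2,0)$ exactly $21$ times, and each of the other twelve nonzero values exactly $49$ times. This is possible because $2\cdot21+12\cdot49=630$.

\smallskip
\emph{Elements with $l_7=0$.} Put $l_5=0$. If $k'<105$, put $l_3=0$. If $k'\ge105$, put $l_3=0,1,1,2,2$ for $h_5=0,1,2,3,4$ respectively. For fixed $k'$, the value of $l_3$ divides the fourteen nonzero pairs $(h_3,h_5)$ into one class of size $14$, or into three classes of sizes $2,6,6$. Put $l_2=0$ on half of each class and $l_2=1$ on the other half, independently of $h_2$.

\smallskip
We check (3). Take two elements of $I_1$ with the same $k'$. By (Z$'$) we may assume that they have the same $l_7$. If $l_7\ne0$, they have the same $l_2$. Either their digits $h_2$ differ, or they have the same $w$ and differ in $h_3$ or $h_5$. If $l_7=0$, let $p$ be the first of $5,3,2$ for which their digits $h_p$ differ. By construction their digits $l_p$ agree. In all cases (Z$'$) applies. Moreover, every element of $I_1$ satisfies one of
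$$l_7\ne0,\qquad l_5=0\ne h_5,\qquad l_3=0\ne h_3 .$$
This gives the statement on $\Psi'$ in (1).

Now fix $l_2\in\{0,1\}$. The next table gives the number of elements of $I_1$ with this $l_2$ and with prescribed $w$ and $l_7$. Its third column applies to each of the three nonzero values of $l_7$ with parity $l_2$.

\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline $w$ & $l_7=0$ & $l_7\neq0$ & total\\
\hline $(0,0)$ & $105\cdot14+210\cdot2$ & $0$ & $6\cdot315$\\
\hline $(1,0)$ or $(2,0)$ & $210\cdot6$ & $15\cdot21$ & $7\cdot315$\\
\hline any other value & $0$ & $15\cdot49$ & $7\cdot315$\\
\hline
\end{tabular}
\end{center}
\medskip

All entries in the last two rows are divisible by $7$. So for each $(l_2,w)$ with $w\ne0$, we can divide the corresponding elements into $315$ groups of seven, with $l_7$ constant on each group. Let $h_7$ take the values $0,\dots,6$ on each group. For each $(l_2,w)$ with $w=0$, divide the elements into $315$ groups of six, and let $h_7$ take the values $1,\dots,6$ on each group. For every $(l_2,w)$, number its groups by $k=0,\dots,314$.

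Two elements with the same $k$ either have different $(l_2,w)$ or belong to the same group. Hence (2) follows from (Z). Finally, every element of $I_1$ has $w\ne0$ or $l_7=0\ne h_7$. This gives the statement on $\Psi$ in (1).
\end{proof}

\subsection{A divisibility obstruction}
The first half of the next proof is a form of Keller's lemma on cube tilings \cite{Ke}.

\begin{lem}\label{lem:divisible}
Let $L\ge1$ be an integer which is not divisible by $6$. Let $\eta_i,\zeta_i,\zeta_i'$ $(1\le i\le n)$ be real numbers such that
$$
\Psi(\eta_i-\eta_j)D_L(\zeta_i-\zeta_j)=0=\Psi'(\eta_i-\eta_j)D_L(\zeta'_i-\zeta'_j)\qquad(i\ne j).
$$
Then $n<210L$.
\end{lem}
\begin{proof}
Suppose that $n\ge210L$, and choose $p\in\{2,3\}$ with $p\nmid L$. For $\theta\in\R/\Z$ put $x(\theta)=(e(j\theta))_{0\le j<p}\in\C^p$. The first equation says that the vectors $x(\eta_i/p)\otimes y_i$ are pairwise orthogonal, where $y_i\in\C^{210L/p}$ is the nonzero tensor product of the vectors belonging to the remaining factors.

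Let $N(\theta)$ be the number of $i$ with $\eta_i/p\equiv\theta \pmod 1$. For a coset $C$ of $\frac1p\Z$ in $\R/\Z$, let $W_C$ be the span of the $y_i$ with $\eta_i/p\in C$. The vectors $x(\theta)$ and $x(\tilde\theta)$ are orthogonal only when $\theta-\tilde\theta\in\frac1p\Z\setminus\Z$. Therefore the spaces $W_C$ are mutually orthogonal, and $N(\theta)\le\dim W_C$ for $\theta\in C$. Thus
$$
n=\sum_\theta N(\theta)\le p\sum_C\dim W_C\le210L .
$$
Equality holds throughout. So $n=210L$, and $N$ is invariant under translation by $1/p$.

In the same way, the second equation shows that the multiset of the numbers $\eta_i/p^2$ modulo $1$ is invariant under translation by $1/p$. Multiplying these numbers by $p$, we see that every value of $N$ is divisible by $p$. Hence $p^2$ divides $n=210L$, which is false.
\end{proof}

\section{Zeros of exponential polynomials}\label{sec:zeros}

We call a family $\mathcal R$ of finite subsets of $\R^2$ \emph{large} if there are $c,\delta>0$ such that, for arbitrarily large $\rho$, some member of $\mathcal R$ is a $\delta$-separated subset of the ball $B(0,\rho)$ with at least $c\rho^2$ points.

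If an exponential polynomial vanishes on a lattice, then its coefficients sum to zero on each coset of the dual lattice. The next lemma extends this to difference sets. The use of a valuation to pass from a variety to a subtorus is a standard idea of tropical geometry, going back to \cite{BG}.

\begin{lem}\label{lem:valuation}
Let $\Gamma\subset\R^2$ be a finitely generated group and let $\mathcal R$ be a large family. There is a subgroup $\Delta\subset\Gamma$ of rank at most $2$ with the following property. If a finite sum $g(\xi)=\sum_{v\in\Gamma}c_v\,e(-v\cdot\xi)$ vanishes on $R-R$ for every $R\in\mathcal R$, then
$$\sum_{v\in w+\Delta}c_v=0\qquad\text{for every }w\in\Gamma.$$
\end{lem}
\begin{proof}
Let $\gamma_1,\dots,\gamma_n$ be a basis of $\Gamma$. If $n\le2$, take $\Delta=\Gamma$. Suppose $n>2$, and define
$$\iota(\xi)=(e(-\gamma_1\cdot\xi),\dots,e(-\gamma_n\cdot\xi))\in\T^n\subset(\C^*)^n .$$
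For $v=\sum v_i\gamma_i$ write $y^v=\prod y_i^{v_i}$. Then $g=\tilde g\circ\iota$, where $\tilde g(y)=\sum c_vy^v$.

Take $R_j\in\mathcal R$ as in the definition of a large family, with $\rho_j\to\infty$, such that $\iota(R_j)$ converges in the Hausdorff metric to a compact set $K\subset\T^n$. Let $B$ be the closed ball of radius $\delta/3$ about $0$. Any closed neighbourhood of $K\cdot\iota(B)$ contains $\iota(R_j+B)$ for large $j$. By Weyl's equidistribution theorem, its Haar measure is bounded below by a positive constant which does not depend on the neighbourhood. Hence $K\cdot\iota(B)$ has positive measure.

The torus $\T^n$ is totally real in $(\C^*)^n$. So a complex subvariety of dimension $s$ meets it in a real algebraic set of dimension at most $s$. If $s\le n-3$, the product of this set with $\iota(B)$ has measure zero. It follows that the Zariski closure of $K$ has an irreducible component $Y$ of dimension at least $n-2$.

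After renumbering, $y_1,\dots,y_{n-2}$ are algebraically independent in the function field $\C(Y)$. Give them rationally independent real values. This defines a monomial valuation on $\C(y_1,\dots,y_{n-2})$ which is trivial on $\C$. Extend it to a valuation $\operatorname{val}$ on $\C(Y)$, and put
$$\Delta=\{v\in\Gamma:\operatorname{val}(y^v)=0\}.$$
This group has rank at most $2$.

Let $g$ be as in the statement. By continuity $\tilde g(y/y')=0$ on $K\times K$, and hence on $Y\times Y$. This means that
$$\sum_vc_v\,y^v\otimes y^{-v}=0\quad\text{in }\C(Y)\otimes_\C\C(Y).$$
Extend the residue map of the valuation ring to a $\C$-linear map $\pi$ from $\C(Y)$ to the residue field. Applying the bilinear map $(a,b)\mapsto\pi(ay^{-w})\pi(by^w)$ gives
$$\sum_vc_v\,\pi(y^{v-w})\pi(y^{w-v})=0 .$$
If $v-w\in\Delta$, the product of the two residues is $1$. Otherwise one of $y^{v-w},y^{w-v}$ has positive valuation, and the product is $0$.
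\end{proof}

\section{A spectral set with no periodic spectrum}\label{sec:main}

\subsection{Construction of $E$}
Put
$$N_1=105^2,\qquad N_2=4,\qquad M_c=N_cK_c,\qquad M=M_1M_2 .$$
Thus $M_1$ is odd, $M_2=8$, and $210^2$ divides $M$. Choose real numbers $\alpha,\beta_1,\dots,\beta_6$ and $0=s_0<s_1<\dots<s_6=1$ such that each of the lists
$$1,\alpha,\beta_1,\dots,\beta_6\qquad\text{and}\qquad1,s_1,\dots,s_5$$
is linearly independent over $\Q$. Let $e_2=(0,1)$ and
$$u_1=(M_2,0),\qquad u_2=(M_1,\alpha),\qquad u_c'=u_c+e_2/M_c\quad(c=1,2).$$
Define
$$S=\{ae_2+j_1u_1+j_2u_2:\ a\in A,\ 0\le j_1<M_1,\ 0\le j_2<M_2\},$$
and define $S'$ in the same way from $A',u_1',u_2'$. The Fourier transforms of their counting measures are
\begin{align*}
P(\xi)&=\Psi(\xi_2)\,D_{M_1}(\xi\cdot u_1)\,D_{M_2}(\xi\cdot u_2),\\
P'(\xi)&=\Psi'(\xi_2)\,D_{M_1}(\xi\cdot u'_1)\,D_{M_2}(\xi\cdot u'_2).
\end{align*}
Let $(S_\nu,P_\nu)$ be $(S,P)$ for odd $\nu$ and $(S',P')$ for even $\nu$. Our set is
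$$
E=\bigcup_{\nu=1}^6\Big(S_\nu+[s_{\nu-1},s_\nu]\times[\beta_\nu,\beta_\nu+1/M]\Big).
$$
The $M$ integers $j_1M_2+j_2M_1$ are distinct, and the points of $A$, as well as those of $A'$, are at least $1/M$ apart. So the rectangles do not overlap, $|E|=210$, and
\begin{equation}\label{eq:FE}
F_E(\xi)=F_{[0,1/M]}(\xi_2)\sum_{\nu=1}^6F_{[s_{\nu-1},s_\nu]}(\xi_1)\,e(-\beta_\nu\xi_2)\,P_\nu(\xi).
\end{equation}
On the horizontal axis $P$ and $P'$ agree, and
\begin{equation}\label{eq:axis}
F_E(t,0)=\frac{210}{M}\,F_{[0,1]}(t)\,D_{M_1}(M_2t)\,D_{M_2}(M_1t).
\end{equation}
Since $M_1$ and $M_2$ are coprime, this function vanishes exactly on $\frac1M\Z\setminus\{0\}$.

\subsection{A spectrum of $E$}

\begin{prop}\label{prop:spectral}
The set $E$ has a spectrum which is the union of two periodic sets.
\end{prop}
\begin{proof}
We use the data of Proposition \ref{prop:design}. Let $c\in\{1,2\}$, $i\in I_c$ and $0\le b<N_c$. Let $b'$ be the least non-negative residue of $b+n_i$ modulo $N_c$, and put
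$$z=b+N_ck(i),\qquad z'=b'+N_ck'(i).$$
Both numbers lie in $\{0,\dots,M_c-1\}$, and $z'-z\equiv n_i\pmod{N_c}$. Since $\gcd(M_c,210^2)=N_c$, there is an integer $m$ with
$$m\equiv z'-z\pmod{M_c},\qquad m\equiv n_i\pmod{210^2}.$$
Define
$$\Lambda_{i,b}=\{\xi\in\R^2:\ \xi_2\in m+M\Z,\ \ \xi\cdot u_c\in z/M_c+\Z\}.$$
This is a translate of a lattice of density $1/M_c$ which depends only on $c$. Each $\xi\in\Lambda_{i,b}$ satisfies
\begin{equation}\label{eq:labels}
\xi_2\equiv n_i\pmod{210^2},\qquad \xi\cdot u_c\in\frac z{M_c}+\Z,\qquad\xi\cdot u_c'\in\frac{z'}{M_c}+\Z .
\end{equation}

Let $\gamma\in\Lambda_{i,b}-\Lambda_{j,\tilde b}$, where $(i,b)\ne(j,\tilde b)$. We claim that $P(\gamma)=P'(\gamma)=0$. If $i$ and $j$ lie in different sets $I_c$, this follows from Proposition \ref{prop:design}(1). Suppose that $i,j\in I_c$.

If the two values of $z$ differ, then $D_{M_c}(\gamma\cdot u_c)=0$ by \eqref{eq:labels}. If they agree, then $k(i)=k(j)$ and $b=\tilde b$. Hence $i\ne j$ and $\Psi(\gamma_2)=0$. Thus $P(\gamma)=0$.

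If the two values of $z'$ differ, then $D_{M_c}(\gamma\cdot u_c')=0$. If they agree, then $k'(i)=k'(j)$. Also $i\ne j$, because $i$ and $b'$ determine $b$. Hence $\Psi'(\gamma_2)=0$. Thus $P'(\gamma)=0$, and the claim is proved.

The claim shows that the sets $\Lambda_{i,b}$ are pairwise disjoint, and by \eqref{eq:FE} it gives $F_E(\gamma)=0$. Now let $\gamma\ne0$ be a difference of two points in the same set $\Lambda_{i,b}$. Then $\gamma_2\in M\Z$. If $\gamma_2\ne0$, the first factor of \eqref{eq:FE} vanishes. If $\gamma_2=0$, then $\gamma_1\in\frac1M\Z\setminus\{0\}$ and \eqref{eq:axis} vanishes.

So the union of all the sets $\Lambda_{i,b}$ is orthogonal for $E$. Its density is
$$\sum_{c=1}^2\frac{r_cK_cN_c}{M_c}=r_1+r_2=210=|E|.$$
By Lemma \ref{lem:complete} it is a spectrum.
\end{proof}

\subsection{Structure of frequent patches}

\begin{prop}\label{prop:patch}
Let $T$ be a finite subset of a translate of $[0,1)\times[0,M)$. Suppose that there is a large family $\mathcal R$ such that $T+R$ is orthogonal for $E$ for every $R\in\mathcal R$. Then $\sharp T<210M$.
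\end{prop}
\begin{proof}
Call the twelve points $b_\nu^-=(s_{\nu-1},\beta_\nu)$ and $b_\nu^+=(s_\nu,\beta_\nu)$ \emph{corners}. By \eqref{eq:FE}, the function $G(\xi)=(2\pi i)^2\xi_1\xi_2F_E(\xi)$ is the exponential polynomial
\begin{equation}\label{eq:G}
G(\xi)=\sum_{\nu=1}^6\big(e(-b^-_\nu\cdot\xi)-e(-b_\nu^+\cdot\xi)\big)\,Q_\nu(\xi),
\end{equation}
where $Q_\nu(\xi)=(1-e(-\xi_2/M))P_\nu(\xi)$. The frequencies of $Q_\nu$ lie in
$$V=\Q\times(\Q+\Q\alpha).$$
This is a three-dimensional vector space over $\Q$, with basis $e_2,u_1,u_2$.

Let $\Gamma$ be generated by the corners and the frequencies of the $Q_\nu$, and let $\Delta$ be given by Lemma \ref{lem:valuation}. For $\gamma\in T-T$ and $R\in\mathcal R$, the function $G(\gamma+\cdot)$ vanishes on $R-R$. So its coefficients sum to zero on each coset of $\Delta$.

\smallskip
\emph{Step 1: separating $P$ and $P'$.} Suppose that $\sum_\nu(x_\nu b^-_\nu+y_\nu b_\nu^+)\in V$ with rational coefficients. The second coordinate gives $x_\nu+y_\nu=0$ for all $\nu$, and the first gives $y_\nu+x_{\nu+1}=0$ for $\nu\le5$. So all coefficients have the same absolute value. Consequently any eleven corners are linearly independent modulo $V$.

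Call two distinct corners \emph{linked} if their difference lies in $\Delta+V$. If five or more corners were linked to other corners, we could find three links which form a forest. They involve at most six corners, so the three differences would be linearly independent modulo $V$. This is impossible, since $\Delta$ has rank at most $2$. Hence there is an unlinked corner with $\nu$ odd, and another with $\nu$ even.

If $b$ is an unlinked corner with index $\nu$, then the only terms of \eqref{eq:G} with frequencies in $b+\Delta+V$ are those of $\pm e(-b\cdot\xi)Q_\nu(\xi)$. Write $Q_\nu(\xi)=\sum_vc_v\,e(-v\cdot\xi)$. We conclude, for both parities of $\nu$, that
\begin{equation}\label{eq:cosets}
\sum_{v\in w+(\Delta\cap V)}c_v\,e(-v\cdot\gamma)=0\qquad(w\in V,\ \gamma\in T-T).
\end{equation}

\smallskip
\emph{Step 2: a one-parameter deformation.} Since $\dim_\Q V=3$, there is a nonzero $\Q$-linear map $\varphi:V\to\Q$ which vanishes on $\Delta\cap V$. By \eqref{eq:cosets}, we have $\sum_vc_v\,e(-v\cdot\gamma-t\varphi(v))=0$ for all real $t$. For odd $\nu$ this sum equals
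$$
\Big(1-e\Big(-\frac{\gamma_2+t\varphi(e_2)}M\Big)\Big)\,\Psi\big(\gamma_2+t\varphi(e_2)\big)\prod_{c=1}^2D_{M_c}\big(\gamma\cdot u_c+t\varphi(u_c)\big).
$$
The factors are analytic in $t$, so one of them vanishes identically. If $\gamma_2\ne0$, it is not the first, because $|\gamma_2|<M$. Thus, for every $\gamma\in T-T$ with $\gamma_2\ne0$, one of the following holds:
\begin{equation}\label{eq:alternative}
\begin{gathered}
\varphi(e_2)=0\ \text{ and }\ \Psi(\gamma_2)=0;\\
\varphi(u_c)=0\ \text{ and }\ D_{M_c}(\gamma\cdot u_c)=0\ \text{ for some }c\in\{1,2\}.
\end{gathered}
\end{equation}
Taking $\nu$ even gives the same alternative for $\Psi'$ and the $u_c'$. On the other hand, $T$ is orthogonal for $E$. So by \eqref{eq:axis},
\begin{equation}\label{eq:horizontal}
\gamma\in T-T,\quad\gamma\ne0,\quad\gamma_2=0\quad\Longrightarrow\quad\gamma_1\in\tfrac1M\Z\setminus\Z .
\end{equation}

\smallskip
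\emph{Step 3: counting.} Suppose first that $\varphi(e_2)\ne0$. By \eqref{eq:alternative} and \eqref{eq:horizontal}, we have $D_{M_1}(\gamma\cdot u_1)D_{M_2}(\gamma\cdot u_2)=0$ for every nonzero $\gamma\in T-T$. Hence $T$ indexes a family of nonzero orthogonal vectors in $\C^M$, and $\sharp T\le M$.

Suppose now that $\varphi(e_2)=0$. Then $\varphi(u_{\bar c})=\varphi(u'_{\bar c})\ne0$ for some $\bar c\in\{1,2\}$. Let $c$ be the other index. We claim that
\begin{equation}\label{eq:reduced}
\Psi(\gamma_2)D_{M_c}(\gamma\cdot u_c)=0=\Psi'(\gamma_2)D_{M_c}(\gamma\cdot u'_c)
\end{equation}
for every $\gamma\in T-T$ outside the group $H=\frac1{M_{\bar c}}\Z\times\{0\}$. If $\gamma_2\ne0$, this follows from \eqref{eq:alternative} and its primed version. If $\gamma_2=0$, then \eqref{eq:horizontal} shows that $\gamma\cdot u_c=\gamma\cdot u_c'=M_{\bar c}\gamma_1$ lies in $\frac1{M_c}\Z$. It is not an integer because $\gamma\notin H$. This proves the claim.

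Choose one point $\xi$ of $T$ in each coset of $H$ which meets $T$. By \eqref{eq:reduced}, the numbers $\xi_2$, $\xi\cdot u_c$ and $\xi\cdot u_c'$ satisfy the hypothesis of Lemma \ref{lem:divisible} with $L=M_c$. Neither $M_1$ nor $M_2$ is divisible by $6$. So fewer than $210M_c$ cosets of $H$ meet $T$. Each of them contains at most $M_{\bar c}$ points of $T$, and therefore $\sharp T<210M$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The product of the spectrum in Proposition \ref{prop:spectral} with $\Z^{d-2}$ is a spectrum of $E\times[0,1]^{d-2}$. This proves (1).

Suppose that $\Lambda$ is a spectrum of $E\times[0,1]^{d-2}$ with finite local complexity. Partition $\R^d$ into a grid of translates of $[0,1)\times[0,M)\times[0,1)^{d-2}$, and consider the $j^d$ cells whose indices lie in $\{0,\dots,j-1\}^d$. By Proposition \ref{prop:standard}, the number of points of $\Lambda$ in a cell is bounded, and its average over these cells tends to the integer $210M$. So for large $j$ a fixed positive proportion of the cells contain at least $210M$ points.

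Up to translation, there are only finitely many possibilities for the intersection of $\Lambda$ with a cell. Hence there are $c>0$ and a set $\widetilde T$ with $0\in\widetilde T$ and $\sharp\widetilde T\ge210M$ such that, for infinitely many $j$, at least $cj^d$ of the cells meet $\Lambda$ in a translate of $\widetilde T$. At least $cj^2$ of these cells lie in a single layer $\R^2\times(w_j+[0,1)^{d-2})$.

The Fourier transform of the unit cube has no zero in $(-1,1)^{d-2}$. Thus the projection to $\R^2$ is injective on the part of $\Lambda$ in this layer, and its image is orthogonal for $E$. Let $T$ be the projection of $\widetilde T$, and let $R_j$ be the projection of the set of translation vectors found in the layer. Then $T+R_j$ is orthogonal for $E$ and contains $R_j$. So the sets $R_j$ are uniformly separated, and they form a large family. Since $\sharp T\ge210M$, this contradicts Proposition \ref{prop:patch}.
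\end{proof}

\section{Spectra of rational polygonal sets}\label{sec:rational}

Let $\Omega$ be a spectral rational polygonal set and write $F=F_\Omega$. We first find a spectrum which is a finite union of sets that are each periodic in one direction, and then we make it periodic. This two-step scheme is the one used for tilings in \cite{B,GT1}. Weak limits of spectra and the asymptotics of $F$ were used for convex polytopes in \cite{GL}.

After a dilation, $\Omega$ has a triangulation with vertices in $\Z^2$. Let $v_1,\dots,v_k$ be pairwise non-parallel primitive integer vectors which include a normal to each edge of the triangulation. Call $\xi$ \emph{generic} if it lies on none of the lines $\R v_j$. Integration over each triangle gives a finite sum
\begin{equation}\label{eq:vertices}
F(\xi)=\sum_{a\in\Z^2}e(-a\cdot\xi)R_a(\xi)\qquad(\xi\text{ generic}),
\end{equation}
where the $R_a$ are rational functions, homogeneous of degree $-2$ and regular at generic points. For a nonzero $v\in\Z^2$, the image of $1_\Omega\,dx$ under $x\mapsto v\cdot x$ has a piecewise affine density with integer break points. Hence
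\begin{equation}\label{eq:line}
t^2F(tv)=t\,g_v(t)+h_v(t),
\end{equation}
where $g_v$ and $h_v$ are continuous and $1$-periodic.

By Proposition \ref{prop:standard}, the spectra of $\Omega$ form a compact space on which $\Z^2$ acts by translation. Fix a spectrum $\Lambda$ in a minimal closed invariant subset. It has the following recurrence property.
\begin{itemize}
\item[(R)] For every finite $B\subset\Lambda$ and every $\varepsilon>0$, the set of $n\in\Z^2$ such that each point of $B+n$ is within $\varepsilon$ of $\Lambda$ is relatively dense.
\end{itemize}

\subsection{Structure of $\Lambda$}

\begin{lem}\label{lem:X}
After a change of coordinates in $GL_2(\Z)$, the set $\Lambda$ is contained in a disjoint union $X=X_0\sqcup X_1$, where $X_0$ is a finite union of cosets of $\Z^2$ and $X_1$ is a finite union of cosets of $\R\times\Z$. Moreover, $F(\mu-\mu')=0$ for $\mu,\mu'\in X$ in each of the following cases:
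\begin{itemize}
\item[(1)] $\mu-\mu'$ is generic;
\item[(2)] one of $\mu,\mu'$ lies in $X_1$, and their second coordinates differ.
\end{itemize}
\end{lem}
\begin{proof}
Put $\iota(\xi)=(e(-\xi_1),e(-\xi_2))$. Let $W$ be the set of $y\in(\C^*)^2$ for which $\sum_ay^aR_a$ is the zero rational function. It is Zariski closed, and it is a proper subset because $F\not\equiv0$.

Let $\lambda,\lambda'\in\Lambda$ and let $u$ be a generic unit vector. By (R) there are $\xi_n\in\Lambda-\lambda'$ with $|\xi_n|\to\infty$, $\xi_n/|\xi_n|\to u$ and $\iota(\xi_n)\to\iota(\lambda-\lambda')$. Passing to the limit in $|\xi_n|^2F(\xi_n)=0$ and using \eqref{eq:vertices}, we get $\sum_a\iota(\lambda-\lambda')^aR_a(u)=0$. Thus $\iota(\lambda-\lambda')\in W$. So the Zariski closure $Y$ of $\iota(\Lambda)$ satisfies $YY^{-1}\subset W$, and $\dim Y\le1$.

If $Y_1,Y_2$ are one-dimensional components of $Y$, then the closure of $Y_1Y_2^{-1}$ is an irreducible curve. It equals $Y_1y^{-1}$ for every $y\in Y_2$. Taking $Y_2=Y_1$ shows that $Y_1$ is a coset of a one-dimensional subtorus. The general case shows that this subtorus is the same for all one-dimensional components. We may assume that it is $\C^*\times\{1\}$.

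The set $X=\{\xi\in\R^2:\iota(\xi)\in Y\}$ now has the required form, and (1) follows from \eqref{eq:vertices}. Statement (2) follows from (1) by moving the point of $X_1$ horizontally and using the continuity of $F$.
\end{proof}

We enlarge the list of vectors, if necessary, so that $v_1=(1,0)$.

\begin{lem}\label{lem:progression}
Let $\lambda,\lambda'\in\Lambda$ and $\lambda-\lambda'=t_0v_j$, where $t_0$ may be $0$. Suppose that $\lambda,\lambda'\in X_0$, or that $\lambda,\lambda'\in X_1$ and $j=1$. Then $F(tv_j)=0$ for every nonzero $t\in t_0+\Z$.
\end{lem}
\begin{proof}
Apply (R) to $\{\lambda,\lambda'\}$ with $\varepsilon$ small. A relatively dense subset of $\Z^2$ contains pairs $n,n'$ for which $n-n'$ is an arbitrarily large multiple of $v_j$. Choose points of $\Lambda$ within $\varepsilon$ of $\lambda+n$ and $\lambda'+n'$. In the first case they are equal to $\lambda+n$ and $\lambda'+n'$, since the points of $X_0$ are uniformly isolated in $X$. In the second case they lie on the same horizontal line. In both cases their difference is $tv_j$, where $|t|$ is large and $t$ is within $2\varepsilon$ of $t_0+\Z$.

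Letting $|t|\to\infty$ and $\varepsilon\to0$ in \eqref{eq:line} gives $g_{v_j}(t_0)=0$. Since $t_0^2F(t_0v_j)=0$, we also have $h_{v_j}(t_0)=0$. The lemma follows from the periodicity of $g_{v_j}$ and $h_{v_j}$.
\end{proof}

Let $D$ be a positive common multiple of the determinants $\det(v_a,v_b)$ with $a\ne b$, and put $q=D^2$.

\begin{lem}\label{lem:weak}
There is a partition $\Lambda=\Lambda^1\sqcup\dots\sqcup\Lambda^k$ such that $\Lambda^j+qv_j=\Lambda^j$ for all $j$, and $\Lambda\cap X_1\subset\Lambda^1$.
\end{lem}
\begin{proof}
Call $j$ \emph{active} at $\mu\in X_0$ if $F(\mu-\mu')\ne0$ for some $\mu'\ne\mu$ in $X_0\cap(\mu+\R v_j)$. This depends only on the coset $\mu+\Z^2$.

Let $\lambda\in\Lambda$. Suppose that $\lambda\in X_1$ and $j=1$, or that $\lambda\in X_0$ and no index other than $j$ is active at $\lambda$. By Lemmas \ref{lem:X} and \ref{lem:progression}, we have $F(\lambda\pm v_j-\lambda')=0$ for every $\lambda'\in\Lambda$ other than $\lambda\pm v_j$. Completeness gives $\lambda\pm v_j\in\Lambda$. It remains to treat a coset $C\subset X_0$ of $\Z^2$ with two active indices $i\ne j$.

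Fix $\lambda_0\in C$. Choose $\mu_0\in\lambda_0+\R v_i$ and $\mu_0'\in\lambda_0+\R v_j$ in $X_0\setminus\{\lambda_0\}$ with $F(\mu_0-\lambda_0)F(\lambda_0-\mu_0')\ne0$. Let $\mu\in\mu_0+D\Z^2$ and $\mu'\in\mu_0'+D\Z^2$ be such that $\xi=\mu-\mu'$ is generic. For $a\ne b$ write $\xi=sv_a+tv_b$, and put
$$\lambda_{ab}=\mu-sv_a=\mu'+tv_b .$$
These points are distinct. As $\mu$ and $\mu'$ vary, $s$ and $t$ stay in fixed cosets of $\Z$. So by \eqref{eq:line}, $F(sv_a)F(tv_b)=U_{ab}(\xi)$ for a fixed rational function $U_{ab}$, and $U_{ij}\not\equiv0$. Parseval's identity and Lemma \ref{lem:X}(1) give
$$
0=|\Omega|F(\xi)=\sum_{\lambda\in\Lambda}F(\mu-\lambda)F(\lambda-\mu')=\sum_{a\ne b}1_\Lambda(\lambda_{ab})\,U_{ab}(\xi).
$$
The functions $U_{ab}$ have only finitely many subsums. Hence there is a nonzero polynomial $\Theta$ such that, whenever $\Theta(\xi)\ne0$, the point $\xi$ is generic and every subsum which vanishes at $\xi$ vanishes identically. Apply a linear functional on the space of rational functions which takes the value $1$ at $U_{ij}$. We obtain constants $\kappa_{ab}$, with $\kappa_{ij}=1$, such that
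\begin{equation}\label{eq:linear}
\sum_{a\ne b}\kappa_{ab}\,1_\Lambda(\lambda_{ab})=0\qquad\text{whenever }\Theta(\mu-\mu')\ne0 .
\end{equation}

For $a\ne i$, consider the translation of $\mu$ by
$$q\,\frac{\det(v_i,v_j)}{\det(v_i,v_a)}\,v_a\in D\Z^2 .$$
It fixes $\lambda_{ab}$ for every $b$, and it moves $\lambda_{ij}$ by $qv_j$. Similarly, for $b\ne j$ there is a translation of $\mu'$ by an element of $D\Z v_b$ which fixes $\lambda_{ab}$ for every $a$ and moves $\lambda_{ij}$ by $qv_i$. Apply the $2k-2$ corresponding difference operators to \eqref{eq:linear}. Only the term $(i,j)$ survives.

As base point take $\mu\in\mu_0+D\Z v_i$ and $\mu'\in\mu_0'+D\Z v_j$, so that $\lambda_{ij}=\lambda_0$. A translated lattice is Zariski dense, so we can arrange that $\Theta\ne0$ at the finitely many points involved. With $\partial_vf=f(\cdot+v)-f$, we get
$$\partial_{qv_i}^{\,k-1}\partial_{qv_j}^{\,k-1}1_\Lambda(\lambda_0)=0\qquad\text{for every }\lambda_0\in C .$$
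A bounded polynomial sequence is constant. Applying this twice gives $\partial_{qv_i}\partial_{qv_j}1_\Lambda=0$ on $C$. Thus on each coset of $q\Z v_i+q\Z v_j$ in $C$, the function $1_\Lambda$ is the sum of a function of the first coordinate and a function of the second. It takes at most two values, so one of the summands is constant. We assign the part of $\Lambda$ in this coset to $\Lambda^i$ or to $\Lambda^j$ accordingly.
\end{proof}

\subsection{A periodic spectrum}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Let $L=qD\Z^2$. Then $L\subset q\Z v_a+q\Z v_b$ for all $a\ne b$. For each $j$, the lines parallel to $v_j$ which meet $\Lambda^j$ fall into finitely many classes modulo $L$. From each class choose a line $\ell$ on which $\Lambda^j$ has the largest number of points per period $qv_j$. Let $\Lambda^*$ be the union of the sets $(\Lambda^j\cap\ell)+L$ over all $j$ and all chosen lines.

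We show that $\Lambda^*$ is orthogonal. Let $\xi=\lambda+n-\lambda'$, where $n\in L$, and where $\lambda\in\Lambda^j$ and $\lambda'\in\Lambda^{j'}$ lie on chosen lines $\ell$ and $\ell'$.

If $j\ne j'$, then $\xi\in\Lambda^j-\Lambda^{j'}$, because $n\in q\Z v_j+q\Z v_{j'}$. So $\xi\ne0$ and $F(\xi)=0$. In particular, the parts of $\Lambda^*$ with different $j$ are disjoint.

Now let $j=j'$ and $\xi\ne0$. If $\xi$ is generic, Lemma \ref{lem:X}(1) applies. If $\xi\in\R v_j$, then $\ell+n=\ell'$. Hence $\ell=\ell'$ and $n\in q\Z v_j$, so $\xi\in\Lambda-\Lambda$. Suppose finally that $\xi\in\R v_a$ with $a\ne j$. If $\lambda$ or $\lambda'$ lies in $X_1$, then $j=1$ and Lemma \ref{lem:X}(2) applies. Otherwise write $n=n_1v_j+n_2v_a$ with $n_1,n_2\in q\Z$, and apply Lemma \ref{lem:progression} to the points $\lambda+n_1v_j$ and $\lambda'$ of $\Lambda\cap X_0$. In every case $F(\xi)=0$.

By the choice of the lines, the density of $\Lambda^*$ is at least that of $\Lambda$, which is $|\Omega|$. By Lemma \ref{lem:complete}, $\Lambda^*$ is a spectrum. Undoing the change of coordinates and the dilation completes the proof.
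\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:decidable}]
We run two searches in parallel.

The first runs over the positive integers $q$ for which $r=q^2|\Omega|$ is an integer. It asks whether there are $b_1,\dots,b_r$ such that the sets $b_i+q\Z^2$ are disjoint and their union is orthogonal. By taking Fourier coefficients, this is equivalent to
$$
\sum_{n\in\Z^2}1_\Omega(x+n/q)\,e\big((b_i-b_j)\cdot n/q\big)=r\delta_{ij}\qquad\text{for almost every }x .
$$
This is a computable finite system of polynomial equations in the unimodular numbers $e(b_{i,1}/q)$ and $e(b_{i,2}/q)$. Its solvability is decidable by Tarski's theorem. By Theorem \ref{thm:rational} and Lemma \ref{lem:complete}, the first search succeeds if and only if $\Omega$ is spectral.

The second looks for an integer $\rho$ such that $[0,\rho]^2$ contains no orthogonal set with $\lceil|\Omega|\rho^2\rceil$ points. This condition says that the minimum of $\sum_{i\ne j}|F(\lambda_i-\lambda_j)|^2$ over a compact cube is positive. The minimum is a computable real number, so such a $\rho$ is found if it exists. If $\Omega$ is spectral, none exists, by Proposition \ref{prop:standard}(3) and averaging over translates of the square.

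Conversely, suppose that such orthogonal sets $\Lambda_\rho$ exist for all $\rho$. We argue as in \cite{K2}. The non-negative function $1-f_\Omega*\delta_{\Lambda_\rho}$ has integral $o(\rho^2)$ over $[0,\rho]^2$. So its integral tends to $0$ over suitable squares whose side lengths tend to infinity. Translate their centres to the origin and pass to a weak limit $\Lambda$. The sets are uniformly separated and $f_\Omega$ is integrable, so $f_\Omega*\delta_\Lambda=1$ almost everywhere, and $\Omega$ is spectral. Hence exactly one of the two searches succeeds.
\end{proof}

\section{General planar spectral sets}\label{sec:questions}

The spectrum in Proposition \ref{prop:spectral} consists of translates of two lattices, and it is invariant under translation by $(1,0)$. We do not know whether anything less regular can be forced in the plane. Does every bounded spectral set in $\R^2$ have a spectrum with at least one nonzero period? Does it have a spectrum which is a finite union of translates of possibly different lattices? A positive answer to the second question would imply that every such set tiles the plane by a lattice with some finite multiplicity.

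\end{document}
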